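# Every geodesic current is a limit of Hitchin representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic currents of Hitchin representations of a closed surface group, taken over all ranks, are dense in Bonahon's space of projective currents. This answers a question of Mirzakhani. In particular, the marked length spectrum of every negatively curved metric is a uniform limit of rescaled Hitchin length spectra, which answers the projective form of a question of Labourie. We prove more: every weighted multicurve, with arbitrary self-intersections, lies in the boundary of the $\mathrm{PSL}_n(\mathbb R)$ Hitchin component for all large $n$. We also identify the large-rank limit of Thurston's asymmetric metric on Hitchin components, and show that in large rank simple curves do not compute this metric.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least 2, and let $\Gamma=\pi_1S$. A *closed curve* is a nontrivial conjugacy class in $\Gamma$. A representation $\Gamma\to\mathrm{PSL}_n(\mathbb R)$ is *Hitchin* if it can be deformed to a Fuchsian representation composed with an irreducible representation of $\mathrm{PSL}_2(\mathbb R)$. Let $\mathrm{Hit}_n$ be the space of their $\mathrm{PGL}_n(\mathbb R)$-conjugacy classes. For even $n$, a representation is *symplectic* if it is conjugate into $\mathrm{PSp}_n(\mathbb R)$.

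Write $\lambda_1\ge\dots\ge\lambda_n$ for the logarithms of the moduli of the eigenvalues, and put $\omega_k=\lambda_1+\dots+\lambda_k$. For $\rho\in\mathrm{Hit}_n$ and $k\le n/2$, set
$$\ell^k_\rho(\gamma)=\omega_k(\rho(\gamma))+\omega_k(\rho(\gamma^{-1})).$$
Thus $\ell_\rho:=\ell^1_\rho$ is the Hilbert length $\lambda_1-\lambda_n$.

Let $\mathcal C$ be Bonahon's space of geodesic currents, with intersection form $i$. By Labourie [L2] and Martone–Zhang [MZ], there is a unique $\mu^k_\rho\in\mathcal C$ with $i(\mu^k_\rho,\gamma)=\ell^k_\rho(\gamma)$ for all $\gamma$.

### The question and previous results

Labourie [L2, end of the introduction] embedded all Hitchin components in one infinite-dimensional space. He asked for the closure of their union, and whether it contains the negatively curved metrics. Labourie and Wentworth [LW, §1] record a version due to Mirzakhani:

> Are the geodesic currents arising from Hitchin representations dense in the space of all geodesic currents?

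We work up to scale. This is necessary, because the entropy of $\ell_\rho$ tends to zero as $n\to\infty$ [PS].

The best results known to us are the following.

* For $n=2$, the closure is Teichmüller space together with the projective measured laminations [Bo].
* For distinct primitive classes $\gamma_1,\dots,\gamma_p$, the set of vectors $(\lambda_1(\rho(\gamma_b)))_b$, over Hitchin representations of all ranks, has nonempty interior [LW].
* For fixed $n$, Reid [R] proved that an oriented boundary current cannot have $n$ coherently oriented, pairwise crossing geodesics in its support. He identified the endpoints of cubic differential rays for $n=3$, and asked which multicurves are boundary currents. See also [BIPP, LTW].

### New results

**Theorem A.** *Let $\mu\in\mathcal C$ be nonzero and let $k\ge1$. There are $\rho_n\in\mathrm{Hit}_n$ and $T_n>0$, for $n\ge 2k$, such that $\mu^k_{\rho_n}/T_n\to\mu$. For even $n$, one can take $\rho_n$ symplectic.*

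*In particular, for every negatively curved Riemannian metric $g$ on $S$ one can arrange that*
$$\sup_\gamma\left|\frac{\ell_{\rho_n}(\gamma)}{T_n\,\ell_g(\gamma)}-1\right|\longrightarrow0 .$$

This follows from a statement in fixed rank.

**Theorem B.** *Let $c_1,\dots,c_r$ be closed curves, not necessarily simple or disjoint, and let $k\ge1$. There is $n_0$ such that the following holds for each $n\ge n_0$. For every nonzero $C=\sum w_ac_a$ with $w_a\ge0$, there are $\rho_m\in\mathrm{Hit}_n$ and $T_m\to\infty$ with $\mu^k_{\rho_m}/T_m\to C$. For even $n$, one can take the $\rho_m$ symplectic.*

By Reid's theorem, $n_0$ must depend on the curves.

Finitely many lengths can be prescribed exactly. For closed curves $\gamma_1,\dots,\gamma_p$, consider the convex cone
$$\mathcal K=\{(i(\mu,\gamma_b))_b:\mu\in\mathcal C\}\subset\mathbb R^p.$$
It contains all Hilbert length vectors of Hitchin representations.

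**Theorem C.** *Let $x$ be an interior point of $\mathcal K$. For every large $n$, and every $T$ sufficiently large in terms of $n$, there is $\rho\in\mathrm{Hit}_n$ with $\ell_\rho(\gamma_b)=Tx_b$ for all $b$. The same holds with $\lambda_1(\rho(\gamma_b))$ in place of $\ell_\rho(\gamma_b)$.*

*If the $\gamma_b$ are primitive and distinct up to inversion, their lengths in any negatively curved metric form an interior point of $\mathcal K$.*

Carvajales, Dai, Pozzetti and Wienhard [CDPW] extended Thurston's asymmetric metric to Hitchin components. For the Hilbert length, their distance is the pullback under $\rho\mapsto\mu^1_\rho$ of
$$d(\mu,\nu)=\log\sup_\gamma\frac{h(\nu)\,i(\nu,\gamma)}{h(\mu)\,i(\mu,\gamma)}.$$
Here $\mu,\nu$ are filling currents, and $h(\mu)$ is the exponential growth rate of $\#\{\gamma:i(\mu,\gamma)\le T\}$. They leave open whether their distances are geodesic. On Teichmüller space the distance is geodesic, and the supremum can be taken over simple curves [T].

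Sapir [Sa] proved that $\bar d(\mu,\nu)=d(\mu,\nu)+d(\nu,\mu)$ is a complete proper metric on the space $\mathbb P\mathcal C_{\rm fill}$ of projective filling currents.

**Theorem D.**

1. *The $\bar d$-completion of the image of $\bigcup_n\mathrm{Hit}_n$ is $\mathbb P\mathcal C_{\rm fill}$. Given $\varepsilon>0$, each bounded subset lies within $\varepsilon$ of the image of $\mathrm{Hit}_n$ for all large $n$. On this limit space $d$ is geodesic.*
2. *Let $c$ be any primitive closed curve, and let $\mathcal N$ be a neighbourhood of $[c]$ in $\mathbb P\mathcal C$. For all large $n$ there are $\rho,\rho'\in\mathrm{Hit}_n$ with*
$$\sup_{[\gamma]\notin\mathcal N}\frac{\ell_{\rho'}(\gamma)}{\ell_\rho(\gamma)}<\frac{\ell_{\rho'}(c)}{\ell_\rho(c)}.$$
*In particular, simple curves do not compute $d$ on $\mathrm{Hit}_n$ for large $n$.*

**Scope.** Our currents are unoriented, as in [Bo]. Oriented Hitchin currents are null-homologous (see [R]), so they cannot be dense among all oriented currents. We do not determine which non-symmetric oriented currents are limits. We also do not decide whether $d$ is geodesic on a fixed $\mathrm{Hit}_n$.

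### Method

A representation can be bent along a simple curve. We construct a substitute for bending along curves that cross.

First we make the given curves straight in the flat metric of a holomorphic $n$-differential (§3). Far out on the corresponding ray of cyclic Higgs bundles, the flat connection is nearly diagonal. Its $n$ entries are indexed by equally spaced tangent directions (§4).

Across a band around each curve, we add a large closed 1-form to the entries pointing to one side, and subtract it from those pointing to the other side. These diagonal changes commute at crossings, so the curvature stays exponentially small. A monotonicity property keeps the entries distinct, however large the changes are. This gives a uniform spectral gap, which lets us correct the connection to a flat one by a continuous deformation (§§5–6).

The asymptotics in §4 belong to the circle of results of Collier–Li [CL] and Mochizuki [Mo]; we prove the version we need. Building flat connections from spectral covers is the idea of non-abelianization [GMN], extended to Lagrangian covers in [CN]. The estimate in §5 is in the spirit of Witten [W], and the correction is a gluing argument in the style of Taubes [Ta].

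## 2. Currents

Fix a hyperbolic metric on $S$. A current is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $\mathbb H^2$. It is *filling* if it has positive intersection with every nonzero current. A closed curve defines a current, with $\gamma^m=|m|\gamma$. We use these standard facts.

**(C1)** The space $\mathcal C$ is metrizable, weighted multicurves are dense in it, and $i$ is bilinear and continuous [Bo].

**(C2)** If $\mu$ is filling, then $\{\nu:i(\mu,\nu)\le1\}$ is compact. Filling closed curves exist [Bo].

**(C3)** A current is determined by its intersection numbers with closed curves. A negatively curved metric $g$ has a filling current $\mu_g$ with $i(\mu_g,\gamma)=\ell_g(\gamma)$ [O].

Hitchin currents are filling, by the Anosov property [L1]. Facts (C1) and (C2) imply:

**(C4)** If $\mu_m\to\mu$ and $\mu$ is filling, then $i(\mu_m,\gamma)/i(\mu,\gamma)\to1$ uniformly in $\gamma$.

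Our construction controls only finitely many lengths. The next proposition shows that this suffices.

**Proposition 2.1.** *Let $c_1,\dots,c_r$ be distinct primitive unoriented closed geodesics. There is a finite set $\mathcal F$ of closed curves with the following property. If $C=\sum w_ac_a$ with $w_a\geq 0$, and $\mu\in\mathcal C$ satisfies $i(\mu,\gamma)=i(C,\gamma)$ for all $\gamma\in\mathcal F$, then $\mu=C$.*

*Proof.* Call the lifts of the $c_a$ *walls*. For a geodesic $G$, let $s_G$ equal $+1$ and $-1$ on its two sides and $0$ on $G$. As in [BIPP], define the invariant pseudo-distance
$$d_\mu(x,y)=\tfrac12\int|s_G(x)-s_G(y)|\,d\mu(G).$$
If $x$ is on the axis of $\gamma$, then $d_\mu(x,\gamma^mx)=m\,i(\mu,\gamma)$ for $m\geq1$. Hence, for every $x$,
$$i(\mu,\gamma)=\lim_{m\to\infty}\tfrac1m\,d_\mu(x,\gamma^mx)\le d_\mu(x,\gamma x).\tag{2.1}$$

*Claim.* If $G$ is not a wall, there are $\alpha,\beta\in\Gamma$ and an open neighbourhood $O$ of $G$ such that
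$$\Lambda(\mu):=i(\mu,\alpha)+i(\mu,\beta)-i(\mu,\beta\alpha)$$
satisfies $\Lambda(\mu)\ge2\mu(O)$ for all $\mu$, and $\Lambda(c_a)=0$ for all $a$.

To prove this, choose $p_0\in G$ and $\delta>0$ with $p_0$ at distance greater than $\delta$ from the union of the walls. Choose $\varepsilon>0$ with $3\varepsilon<\tanh\delta$. Let $x_-,x_+\in G$ lie on opposite sides of $p_0$. For $p\notin G$ close to $p_0$, the oriented lines $x_-p$ and $px_+$ cross at $p$ with angle less than $\varepsilon$.

Axes of elements of $\Gamma$ are dense among oriented geodesics. Perturbing these two lines and passing to powers, we obtain $\alpha,\beta\in\Gamma$ of translation length at least 1 such that:

* their oriented axes cross, with angle less than $\varepsilon$, at a point $p$ at distance greater than $\delta$ from all walls;
* $G$ strictly separates $p$ from both $\alpha^{-1}p$ and $\beta p$.

Let $O$ be the open set of geodesics with this separation property. By (2.1),
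$$\Lambda(\mu)\ge d_\mu(\alpha^{-1}p,p)+d_\mu(p,\beta p)-d_\mu(\alpha^{-1}p,\beta p)\ge2\mu(O).$$

Now let $P$ be the broken geodesic formed by the $\langle\beta\alpha\rangle$-translates of $[\alpha^{-1}p,p]\cup[p,\beta p]$. Its segments have length at least 1, its corners lie in $\Gamma p$, and it turns by less than $\varepsilon$ at each corner.

Suppose that a wall $W$ meets $P$ twice. Let $f$ be the hyperbolic sine of the signed distance to $W$, with the sign chosen so that $f>0$ between two consecutive meetings. Along geodesics $f''=f$, and $|\nabla f|=\sqrt{1+f^2}$. So the maximum of $f$ between these meetings occurs at a corner $z$.

The incoming derivative at $z$ is nonnegative, so the outgoing derivative is at least $-\varepsilon\sqrt{1+f(z)^2}$. One unit further along the outgoing segment, $f$ is still at most $f(z)$: either that point lies between the two meetings, or $f$ is negative there. Hence
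$$f(z)\cosh1-\varepsilon\sqrt{1+f(z)^2}\,\sinh1\le f(z).$$
This gives $\tanh\operatorname{dist}(z,W)\le\varepsilon\coth\frac12<3\varepsilon$, a contradiction.

Thus each wall meets $P$ at most once, and $d_{c_a}$ is additive along $P$. By (2.1), $\Lambda(c_a)=0$. This proves the claim.

The unit vectors tangent to the $c_a$ have an open neighbourhood $N\subset T^1S$ that contains no other complete orbit of the geodesic flow. Indeed, a geodesic that always stays nearly tangent to the $c_a$ has a lift at bounded distance from a single wall.

By compactness, finitely many sets $O$ from the claim contain a lift of every geodesic that leaves $N$. Put the corresponding $\alpha,\beta,\beta\alpha$ in $\mathcal F$. If $\mu$ agrees with $C$ on these curves, then $\mu(O)=0$ for each of these sets. So $\mu$ is supported on walls, and $\mu=\sum w'_ac_a$.

By (C3), the functions $i(c_a,\cdot)$ are linearly independent. Adding finitely many curves to $\mathcal F$ therefore forces $w'=w$. ∎

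## 3. Making finitely many curves straight

Let $q\ne0$ be a holomorphic $n$-differential on a Riemann surface structure $X$ on $S$, with zero set $Z$. It defines the flat cone metric $|q|^{2/n}$. Put
$$\Sigma=\{v\in T(X\setminus Z):q(v,\dots,v)=1\}.$$
This is an $n$-sheeted cover of $X\setminus Z$. Each fibre $\Sigma_x$ consists of $n$ equally spaced unit vectors, and local sections are parallel. The cover is connected exactly when the rotational holonomy is the whole group of $n$-th roots of unity.

We regard a 1-form $\eta$ on $\Sigma$ as a family of covectors $\eta_v\in T_x^*X$, indexed by $v\in\Sigma_x$. The flat metric defines a closed 1-form $\theta$ on $\Sigma$ by
$$\theta_v=\langle v,\cdot\rangle .$$

Call a closed geodesic of a flat cone metric *straight* if it avoids the cone points. Suppose all cone angles exceed $2\pi$. Then the universal cover is CAT(0), and two lifts of straight geodesics cross transversally exactly when their endpoints are linked. So the number of transverse crossings of two straight geodesics, counted as pairs of parameters, is their intersection number.

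**Proposition 3.1.** *Let $c_1,\dots,c_r$ be distinct primitive unoriented closed curves. There is $\vartheta\in(0,\pi/2)$ such that, for every sufficiently large $n$, there is a pair $(X,q)$ with these properties:*

1. *each $c_a$ has a straight representative;*
2. *all transverse crossings of these representatives have angle in $[\vartheta,\pi-\vartheta]$;*
3. *$\Sigma$ is connected.*

*Proof.* **Step 1: a flat metric.** Realize the curves as hyperbolic geodesics. Extend their union to a geodesic triangulation $\mathcal T_0$ of $S$. We replace each triangle by a flat cone triangle with the same side lengths and corner angles.

On each side, erect a Euclidean trapezoid of small height $\varepsilon$, whose base angles are half the two adjacent hyperbolic angles. The two legs at a corner of angle $\alpha$ both have length $\varepsilon/\sin(\alpha/2)$. So the three trapezoids glue to an annulus. Fill it with the Euclidean triangle whose sides are their three top sides.

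The Euclidean comparison triangle of a hyperbolic triangle has strictly larger angles. For small $\varepsilon$, the inner angle $\alpha'$ corresponding to $\alpha$ therefore exceeds $\alpha$. The cone angle at that inner vertex is $2\pi+\alpha'-\alpha\in(2\pi,3\pi)$.

Gluing these triangles gives a flat cone metric on $S$. Its cone set $Z$ has three points inside each triangle. All angles at vertices of $\mathcal T_0$ are unchanged, so these vertices are regular and the $c_a$ are straight.

**Step 2: nearby finite holonomy.** Let $H=H_1(S\setminus Z;\mathbb Z)$, and let $\chi:H\to U(1)$ be the rotational holonomy. It is nontrivial, and $\chi(c_a)=1$.

For each $a$, choose an edge of $\mathcal T_0$ on $c_a$. Join cone points in the two adjacent triangles by an arc across that edge. This arc meets $c_a$ once and meets no other $c_b$. Intersection with these arcs shows that $c_1,\dots,c_r$ extend to a basis $c_1,\dots,c_r,d_1,\dots,d_s$ of $H$. Since $\chi\ne1$, we have $s\ge1$.

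The primitive $n$-th roots of unity equidistribute as $n\to\infty$. So there are characters $\chi_n\to\chi$, with values in the $n$-th roots of unity, such that $\chi_n(c_a)=1$ and $\chi_n(d_1)$ is primitive.

**Step 3: realizing $\chi_n$.** We use the linear description of flat surfaces, as in [V]. Cut the trapezoids into triangles, obtaining a triangulation with vertex set $Z'\supset Z$. Push each $c_a$ to a nearby parallel geodesic that avoids $Z'$.

Place each triangle in $\mathbb C$, preserving orientation. The gluing from $\Delta$ to $\Delta'$ across an edge $e$ has a rotational part $u_e\in U(1)$. The side vectors satisfy
$$z_{\Delta',e}=-u_ez_{\Delta,e},\qquad\sum_{e\subset\Delta}z_{\Delta,e}=0 .$$
The first equations leave one unknown per edge. A linear relation among the remaining equations is a family of numbers $y_\Delta$ with $y_\Delta=u_ey_{\Delta'}$ across every edge. Such a family vanishes because $\chi\ne1$. The system therefore has full rank, and its solution space varies continuously with $(u_e)$.

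Choose cocycles $u^{(n)}\to u$ on the dual graph representing the pullbacks of $\chi_n$ to $S\setminus Z'$. Choose corresponding solutions $z^{(n)}\to z$. For large $n$, they define a flat cone metric on $S$ with holonomy $\chi_n$.

The cone angles at $Z$ still exceed $2\pi$. The angles at $Z'\setminus Z$ are multiples of $2\pi$ close to $2\pi$, so these points are regular. The parallel $n$-differential of norm one extends holomorphically over $Z$, with zeros there. Its cover $\Sigma$ is connected, by the choice of $\chi_n(d_1)$.

Since $\chi_n(c_a)=1$, the chain of triangles crossed by $c_a$ still closes up by a translation. For large $n$, it therefore contains a straight closed geodesic close to the old one. Transverse crossings persist. There are no new ones, because their number is the intersection number. Their angles converge, which gives (2). ∎

## 4. The cyclic ray

In §§4–5 we fix $n$, $X$ and $q$. Norms and Hodge stars use the hyperbolic metric of $X$. Constants do not depend on the parameter $t\ge1$.

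A quantity is *negligible* if it is $O(e^{-ct})$ for some $c>0$. For quantities defined only over $X\setminus Z$, this is meant uniformly on each compact subset. Multiplication by a power of $t$ preserves negligibility.

**Proposition 4.1.** *For each $t\ge1$ there are an oriented Euclidean bundle $E\to X$ of rank $n$, a metric connection $\nabla$, and a 1-form $\Psi$ with values in traceless symmetric endomorphisms, with these properties.*

**(a)** *The connection $\nabla-\Psi$ is flat with Hitchin holonomy. Moreover $F_\nabla=-\Psi\wedge\Psi$, $d^\nabla\Psi=0$ and $\operatorname{div}\Psi=0$.*

**(b)** *$|\Psi|\le Ct$ on $X$.*

**(c)** *For $x\notin Z$ there is an orthonormal basis $(e_v)_{v\in\Sigma_x}$ of $E_x$, defined up to signs and locally smooth. Let $P_v$ be the orthogonal projection onto $\mathbb Re_v$. Then $\nabla e_v$ and $\Psi-t\sum_v\theta_vP_v$ are negligible.*

**(d)** *If $n$ is even, there is a parallel orthogonal complex structure $J$ on $E$ with $J\Psi=-\Psi J$ and $JP_vJ^{-1}=P_{-v}$.*

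*Proof.* Choose a square root of the canonical bundle $K$. Put $L_j=K^{(n+1-2j)/2}$ and $\mathcal E=\bigoplus_{j=1}^nL_j$, and read indices modulo $n$. Let $\Phi$ have components $L_j\to L_{j+1}\otimes K$ equal to $t/2$ for $j<n$, and to $tq/2$ for $j=n$.

The Higgs bundles $(\mathcal E,\pm\Phi)$ are isomorphic to points of the Hitchin section. We use the following facts from [H, Ba]. The harmonic metric is diagonal, and its restrictions to $L_j$ and $L_{n+1-j}$ are dual. Its Chern connection $\nabla$ satisfies $F_\nabla+[\Phi,\Phi^*]=0$. With $\Psi=\Phi+\Phi^*$, the flat connections $\nabla\pm\Psi$ have Hitchin holonomy. They preserve the real structure $\tau$ determined by the metric and the pairings $L_j\otimes L_{n+1-j}\to\mathcal O$.

Let $E$ be the fixed subbundle of $\tau$. Since $\Phi$ is holomorphic, $d^\nabla\Psi=0$ and $\operatorname{div}\Psi=0$. This gives (a).

Take a local coordinate with $q=dz^n$. Write $|dz^{(n+1-2j)/2}|^2=e^{u_j}$, and let $s_j$ be the corresponding unit sections. Then $\sum u_j=0$ and $\tau s_j=s_{n+1-j}$. Also
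$$\nabla s_j=\tfrac12(\partial-\bar\partial)u_j\,s_j,\qquad\Phi s_j=\tfrac t2e^{(u_{j+1}-u_j)/2}s_{j+1}\,dz.\tag{4.1}$$
With $\Delta=4\partial_z\partial_{\bar z}$, Hitchin's equation reads
$$\Delta u_j=t^2\big(e^{u_j-u_{j-1}}-e^{u_{j+1}-u_j}\big).\tag{4.2}$$

*Proof of (b).* Write the hyperbolic metric as $e^\varphi|dz|^2$, with Laplacian $\Delta_0$. The functions $p_j=t^2e^{u_{j+1}-u_j-\varphi}$ are, up to a fixed factor, the squared norms of the components of $\Phi$. They extend smoothly to $X$, their sum $p$ is positive, and $\prod p_j\le Ct^{2n}$. By (4.2), away from $Z$,
$$\Delta_0\log p_j=2p_j-p_{j-1}-p_{j+1}-2.$$
Convexity of $(x_j)\mapsto\log\sum e^{x_j}$ then gives
$$p\,\Delta_0\log p\ge\sum_j(p_j-p_{j+1})^2-2p.$$
This extends over $Z$ by continuity. At a maximum of $p$ it yields $p\le n\min_jp_j+C\sqrt p\le Ct^2+C\sqrt p$. Hence $p\le Ct^2$.

*Proof of (c).* Put $V=\sum u_j^2$ and $d_j=u_{j+1}-u_j$. Since $\sum u_j=\sum d_j=0$, we have $\max d_j\ge c\sqrt V$. By (4.2),
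$$\Delta V\ge2t^2\sum_jd_j(e^{d_j}-1)\ge c_0t^2(V+V^2)$$
for some $c_0>0$.

Consider a coordinate disc $|z|<2R$ with closure away from $Z$. For a large constant $C$, the function $C(4R^2-|z|^2)^{-2}$ is a supersolution of $\Delta V=c_0V^2$. By the maximum principle, $V\le C_1$ on $|z|\le R$, independently of $t$.

Put $\kappa=\sqrt{c_0}\,t$ and $z=x+\sqrt{-1}\,y$. On $|z|\le R$, a second comparison gives
$$V\le2C_1e^{-\kappa R/\sqrt2}(\cosh\kappa x+\cosh\kappa y).$$
Evaluating at the centre shows that the $u_j$ are negligible. By (4.2) and the interior gradient estimate, so are the $du_j$.

For $v\in\Sigma_x$, let $\zeta=dz(v)$, which is an $n$-th root of unity. Define, up to sign,
$$e_v=n^{-1/2}\sum_{j=1}^n\zeta^{\,j-(n+1)/2}s_j .$$
These vectors are orthonormal and fixed by $\tau$. Up to sign, they do not depend on the coordinate. The shift $s_j\mapsto s_{j+1}$ multiplies $e_v$ by $\zeta^{-1}$, and $\theta_v=\operatorname{Re}(\zeta^{-1}dz)$. Now (c) follows from (4.1).

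*Proof of (d).* Let $J$ act on $L_j$ by $(-1)^j\sqrt{-1}$. For even $n$, it is parallel and unitary, commutes with $\tau$, anticommutes with $\Phi$, and sends $e_v$ to $\pm e_{-v}$. ∎

## 5. Deforming the spectral form

The next theorem replaces $\theta$ by a closed form that need not be harmonic or close to $\theta$.

**Theorem 5.1.** *Assume that $\Sigma$ is connected. Let $\mathcal B\ni0$ be a compact convex subset of a finite-dimensional space of smooth, closed, compactly supported real 1-forms on $\Sigma$. For $\eta\in\mathcal B$, put $\xi=\theta+\eta$. Assume that, for all $\eta\in\mathcal B$ and $x\notin Z$,*
$$\sum_{v\in\Sigma_x}\eta_v=0,\qquad\xi_v\ne\xi_{v'}\quad\text{for distinct }v,v'\in\Sigma_x.\tag{5.1}$$
*Then for all large $t$ there is a continuous map $\mathcal B\to\mathrm{Hit}_n$, $\eta\mapsto\rho_{t,\eta}$, with the following property.*

*Let $\gamma$ be a smooth immersed loop in $X\setminus Z$ whose lifts $v_1,\dots,v_n$ to $\Sigma$ are closed. Suppose that $\xi_{v_j}(\dot\gamma)>\xi_{v_l}(\dot\gamma)$ along $\gamma$ whenever $j\le k<l$ and $\eta\in\mathcal B$. Then, as $t\to\infty$, uniformly in $\eta$,*
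$$\omega_k(\rho_{t,\eta}(\gamma))=t\sum_{j\le k}\int_\gamma\xi_{v_j}+o(1).\tag{5.2}$$

*If $n$ is even and $\eta_{-v}=-\eta_v$ for all $\eta\in\mathcal B$, the representations can be taken symplectic.*

We use the convention that $\rho(\gamma)$ is conjugate to parallel transport around $\gamma$.

*Proof.* All estimates are uniform in $\eta\in\mathcal B$. An unmarked norm $\|\cdot\|$ is the $L^2(X)$ norm.

Let $U$ be the complement of small disjoint open discs around the points of $Z$. Choose it so that all $\eta\in\mathcal B$ are supported over its interior. The preimage $\Sigma_U$ is compact and connected.

**Step 1: an almost flat connection.** With the objects of Proposition 4.1, set
$$N=\sum_v\eta_vP_v,\qquad\Psi'=\Psi+tN,\qquad D'=\nabla-\Psi'.$$
The form $N$ is symmetric and traceless, and extends by zero to $X$. The curvature of $D'$ is
$$F'=-t\,d^\nabla N+t(\Psi\wedge N+N\wedge\Psi)+t^2N\wedge N .$$
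The first term is negligible because $d\eta=0$ and $\nabla P_v$ is negligible. The last term vanishes because $N$ is diagonal in the basis $(e_v)$. The middle term is negligible because $\Psi$ is diagonal up to a negligible error on $U$. Thus $F'$ is negligible on $X$.

Let $\mathfrak g=\mathfrak{sl}(E)$, with its Hilbert–Schmidt metric. In the symplectic case, let $\mathfrak g$ instead be the subbundle of endomorphisms that infinitesimally preserve $\langle J\cdot,\cdot\rangle$. In that case $N$ anticommutes with $J$. So in both cases $\Psi'$ and $F'$ take values in $\mathfrak g$.

For a section $\sigma$ of $\mathfrak g$, put
$$B\sigma=\nabla\sigma+[\Psi',\sigma],\qquad\mathcal L=B^*B .$$
Since $\Psi'$ is symmetric, $\operatorname{ad}\Psi'$ is self-adjoint. Hence $*d^{D'}{*b}=-B^*b$ for every $\mathfrak g$-valued 1-form $b$. Also $*b\wedge *b=b\wedge b$. It follows that $D'+*B\sigma$ is flat exactly when
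$$\mathcal L\sigma=*F'+*(B\sigma\wedge B\sigma).\tag{5.3}$$
Expanding in an orthonormal tangent frame gives
$$\mathcal L=\nabla^*\nabla+\sum_{j=1}^2(\operatorname{ad}\Psi'_j)^2-\operatorname{ad}(\operatorname{div}\Psi').\tag{5.4}$$

**Step 2: a uniform spectral gap.** We claim that, for large $t$,
$$\|\sigma\|^2+\|\nabla\sigma\|^2\le C\langle\mathcal L\sigma,\sigma\rangle.\tag{5.5}$$

Over $U$, write $\sigma=\sigma^{\rm d}+\sigma^{\rm o}$ for the diagonal and off-diagonal parts in the basis $(e_v)$. Let $\epsilon_t$ denote a negligible constant, which may change from line to line.

By (5.1) and compactness, $|\xi_v-\xi_{v'}|$ has a positive lower bound over $U$ for $v\neq v'$. Hence, on $U$,
$$|[\Psi',\sigma]|^2\ge ct^2|\sigma^{\rm o}|^2-\epsilon_t|\sigma|^2 .$$

Since $\operatorname{div}\Psi=0$, the section $\operatorname{div}\Psi'$ vanishes outside $U$. On $U$ it equals $t\sum_v(\operatorname{div}\eta_v)P_v$ up to a negligible error. So, on $U$,
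$$|\langle[\operatorname{div}\Psi',\sigma],\sigma\rangle|\le Ct|\sigma^{\rm o}|^2+\epsilon_t|\sigma|^2 .$$
For large $t$ we have $ct^2-Ct\ge1$. Then (5.4) gives
$$\langle\mathcal L\sigma,\sigma\rangle\ge\|\nabla\sigma\|^2+\|\sigma^{\rm o}\|^2_{L^2(U)}-\epsilon_t\|\sigma\|^2.\tag{5.6}$$

The diagonal entries define a function $f(v)=\operatorname{tr}(P_v\sigma)$ on $\Sigma_U$. Its mean is zero, because $\sigma$ is traceless. Also $|df|\le|\nabla\sigma|+\epsilon_t|\sigma|$. The Poincaré inequality on the fixed connected surface $\Sigma_U$ gives
$$\|\sigma^{\rm d}\|_{L^2(U)}\le C\|\nabla\sigma\|+\epsilon_t\|\sigma\| .$$
Kato's inequality $\big|d|\sigma|\big|\le|\nabla\sigma|$ and the scalar Poincaré inequality on $X$ give
$$\|\sigma\|\le C\big(\|\nabla\sigma\|+\|\sigma\|_{L^2(U)}\big).$$
Together these show that $\|\sigma\|\le C(\|\nabla\sigma\|+\|\sigma^{\rm o}\|_{L^2(U)})$ for large $t$. With (5.6), this proves (5.5).

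**Step 3: bounds for the inverse.** The operator $\mathcal L$ is elliptic and self-adjoint. By (5.5), it is an isomorphism $W^{2,2}\to L^2$, and
$$\|\sigma\|+\|\nabla\sigma\|\le C\|\mathcal L\sigma\|.$$
The zeroth-order terms in (5.4) are $O(t^2)$, so $\|\nabla^*\nabla\sigma\|\le Ct^2\|\mathcal L\sigma\|$. The curvature $F_\nabla$ is also $O(t^2)$. The Bochner formula for the 1-form $\nabla\sigma$ therefore gives
$$\|\nabla^2\sigma\|^2\le\|\nabla^*\nabla\sigma\|^2+\|[F_\nabla,\sigma]\|^2+Ct^2\|\nabla\sigma\|^2\le Ct^4\|\mathcal L\sigma\|^2 .$$

By Kato's inequality, we can apply the scalar Sobolev and trace inequalities to $|\sigma|$ and $|\nabla\sigma|$. Their constants do not depend on $t$. Since $|B\sigma|\le|\nabla\sigma|+Ct|\sigma|$, we obtain
$$\|B\sigma\|_{L^4(X)}\le Ct^2\|\mathcal L\sigma\|,\qquad\|B\sigma\|_{L^2(\gamma)}\le C_\gamma t^2\|\mathcal L\sigma\|\tag{5.7}$$
for each fixed smooth immersed loop $\gamma$.

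**Step 4: correction to a flat connection.** Put $\phi=\mathcal L\sigma$ and
$$Q(\phi)=*(B\mathcal L^{-1}\phi\wedge B\mathcal L^{-1}\phi).$$
Equation (5.3) becomes $\phi=*F'+Q(\phi)$. By (5.7),
$$\|Q(\phi)-Q(\phi')\|\le Ct^4(\|\phi\|+\|\phi'\|)\|\phi-\phi'\| .$$
For large $t$, the map $\phi\mapsto *F'+Q(\phi)$ is a $\frac12$-contraction of the closed $L^2$ ball of radius $t^{-5}$. Its fixed point satisfies $\|\phi\|\le2\|F'\|$.

The section $\sigma=\mathcal L^{-1}\phi$ lies in $W^{2,2}$. So the right side of (5.3) lies in $L^p$ for every finite $p$, and elliptic bootstrapping shows that $\sigma$ is smooth. Put $A=*B\sigma$. Then $D'+A$ is a smooth flat connection. It preserves the volume form, and in the symplectic case it preserves the symplectic form. Let $\rho_{t,\eta}$ be its holonomy. By (5.7), $\|A\|_{L^2(\gamma)}$ is negligible.

Fix $t$. The operator $\mathcal L$, its inverse and the fixed point depend continuously on $\eta$. Thus $\sigma$ is continuous in $W^{2,2}$, and the restriction of the connection to any fixed loop is continuous in $L^2$. So the holonomy is continuous in $\eta$.

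At $\eta=0$ we have $F'=0$ and $A=0$, and the holonomy is Hitchin. Since $\mathcal B$ is convex, every $\rho_{t,\eta}$ is Hitchin.

**Step 5: eigenvalues.** Parametrize $\gamma$ by $[0,1]$, and use the frame $e_{v_1},\dots,e_{v_n}$ along it. Parallel transport solves
$$x'=\big(t\operatorname{diag}(\xi_{v_j}(\dot\gamma))+M(s)\big)x,$$
where $\int_0^1|M|$ is negligible.

The equation on the $k$-th exterior power has the same form. Its first diagonal coefficient $m(s)=\sum_{j\le k}\xi_{v_j}(\dot\gamma)$ exceeds all the others by a fixed positive amount.

Multiply the propagator of this equation by $\exp(-t\int m)$, and call the result $Y$. Let $Y_0$ be the same object with $M=0$. Over every forward time interval, $Y_0$ has norm at most 1. Duhamel's formula and Gronwall's inequality give
$$|Y(1)-Y_0(1)|\le\exp\Big(C\int_0^1|M|\Big)-1\longrightarrow0 .$$
Moreover, $Y_0(1)$ tends to the projection onto the first coordinate. The frames at times 0 and 1 differ only by signs. So the spectral radius of the normalized holonomy tends to 1, which is (5.2). ∎

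## 6. Bending along curves that cross

**Proposition 6.1.** *Let $c_1,\dots,c_r$ be distinct primitive unoriented closed curves, and let $k\ge1$. For every sufficiently large $n$ there is a constant $L$ with the following property.*

*For every $R>0$ and all $t\ge t_0(n,R)$, there is a continuous map $[0,R]^r\to\mathrm{Hit}_n$, $w\mapsto\rho_{t,w}$, such that*
$$\Big|\frac{\omega_k(\rho_{t,w}(c_b^{\pm1}))}{kt}-\sum_aw_a\,i(c_a,c_b)\Big|\le L\qquad(1\le b\le r).\tag{6.1}$$
*For even $n$, the representations are symplectic.*

The constant $L$ does not depend on $R$.

*Proof.* Take $(X,q)$ from Proposition 3.1, with $n$ so large that
$$(k+2)\pi/n<\sin\vartheta.\tag{6.2}$$
In this proof, lengths and angles refer to the flat metric.

For small $\delta$, each straight curve $c_a$ is the core of a locally isometric immersion
$$\iota_a:(\mathbb R/l_a\mathbb Z)\times[-\delta,\delta]\to X\setminus Z .$$
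Let $y$ be the transverse coordinate. The cover $\Sigma$ pulls back to a trivial cover of this cylinder, and $dy(v)$ is constant on each sheet.

Multiply $q$ by a generic unit complex number. Then, for each $a$, the $n$ numbers $dy(v)$ are distinct, and so are the $n$ numbers $\langle v,\dot c_a\rangle$. Let $m_a$ be the median of the numbers $dy(v)$. Since the directions are equally spaced, $|m_a|\le2\pi/n$. For even $n$, we have $m_a=0$.

Choose a smooth function $\beta\ge0$ with compact support in $(-\delta,\delta)$ and integral 1. For $v\in\Sigma_x$, define
$$\eta^w_v=\sum_aw_a\sum_{p\in\iota_a^{-1}(x)}\operatorname{sgn}\big(dy_p(v)-m_a\big)\,\beta(y(p))\,dy_p,\tag{6.3}$$
where $\operatorname{sgn}0=0$.

The signs are constant on sheets over each cylinder. So $\eta^w$ is a smooth, closed, compactly supported form on $\Sigma$. By the choice of the median, $\sum_v\eta^w_v=0$. For even $n$, we have $\eta^w_{-v}=-\eta^w_v$.

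The sign function is nondecreasing, so each term of (6.3) contributes nonnegatively to $(\eta^w_v-\eta^w_{v'})(v-v')$. With $\xi=\theta+\eta^w$, it follows that
$$(\xi_v-\xi_{v'})(v-v')\ge|v-v'|^2>0\qquad(v\ne v').$$
Thus (5.1) holds for all $w\ge0$. Apply Theorem 5.1 to $\mathcal B=\{\eta^w:w\in[0,R]^r\}$.

Let $\gamma$ be $c_b$ with either orientation, parametrized by arclength. Order the sheets along it so that
$$\langle v_1,\dot\gamma\rangle>\dots>\langle v_n,\dot\gamma\rangle.$$
Then $|v_j-\dot\gamma|\le k\pi/n$ for $j\le k$.

Each passage of $\gamma$ through the cylinder of $c_a$ is of one of two kinds. It may be parallel to the core, in which case $dy(\dot\gamma)=0$. Otherwise it crosses the whole cylinder, and $|dy(\dot\gamma)|\ge\sin\vartheta$. There are exactly $i(c_a,c_b)$ passages of the second kind. On each of them, (6.2) gives
$$\operatorname{sgn}(dy(v_j)-m_a)=\operatorname{sgn}dy(\dot\gamma)\qquad(j\le k).$$
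Consequently, for $j\le k$,
$$\eta^w_{v_j}(\dot\gamma)=\sum_aw_a\sum_p\beta(y(p))\,|dy_p(\dot\gamma)|=\max_v\eta^w_v(\dot\gamma).$$

So $\xi_{v_j}(\dot\gamma)>\xi_{v_l}(\dot\gamma)$ whenever $j\le k<l$. Moreover, for $j\le k$,
$$\int_\gamma\xi_{v_j}=l_b\langle v_j,\dot\gamma\rangle+\sum_aw_a\,i(c_a,c_b).$$
Now (5.2) gives (6.1) with $L=1+\max_bl_b$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B.** We may assume that the $c_a$ are primitive and distinct up to inversion. Take $\mathcal F$ from Proposition 2.1, and add a filling curve to it. Apply Proposition 6.1 to the $c_a$ together with the primitive curves underlying $\mathcal F$. This determines $n_0$. Fix $n\ge n_0$.

For each integer $m\ge1$, give $c_a$ the weight $mw_a$, and give the additional curves weight zero. Choose $t_m\ge1$ large enough for (6.1). Let $\rho_m$ be the resulting representation, and put $T_m=2kmt_m$.

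Adding (6.1) for the two orientations gives
$$i(\mu^k_{\rho_m}/T_m,\gamma)=i(C,\gamma)+O(1/m)\qquad(\gamma\in\mathcal F).$$
Since $\mathcal F$ contains a filling curve, (C2) shows that the sequence $\mu^k_{\rho_m}/T_m$ is precompact. By Proposition 2.1, every limit point equals $C$. ∎

**Proof of Theorem A.** Fix a metric inducing the topology of $\mathcal C$. Let $\mathcal H_n$ be the set of positive multiples of the currents $\mu^k_\rho$ with $\rho\in\mathrm{Hit}_n$. For even $n$, use only symplectic $\rho$.

By (C1), every open neighbourhood of $\mu$ contains a nonzero weighted multicurve. By Theorem B, it therefore meets $\mathcal H_n$ for all large $n$. Hence $\operatorname{dist}(\mu,\mathcal H_n)\to0$, which is the first assertion. The second follows from (C3) and (C4). ∎

**Proof of Theorem C.** Choose a simplex in $\mathcal K$ containing $x$ in its interior. By (C1), we may take its vertices to come from weighted multicurves. Let $c_1,\dots,c_r$ list their primitive components, together with the primitive curves underlying the $\gamma_b$.

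On a small closed ball $\mathbb B$ about $x$, of radius $\delta$, barycentric coordinates give a continuous map $y\mapsto w(y)\in[0,\infty)^r$ with
$$\sum_aw_a(y)\,i(c_a,\gamma_b)=y_b .$$

Apply Proposition 6.1 with $k=1$. For $M>0$ and $t$ large in terms of $M$, define the continuous map
$$G(y)=\Big(\frac{\ell_{\rho_{t,Mw(y)}}(\gamma_b)}{2Mt}\Big)_b .$$
By (6.1), $|G(y)-y|\le L'/M$, where $L'$ is independent of $M$ and $t$.

Fix $M\ge L'/\delta$. Then $y\mapsto x+y-G(y)$ maps $\mathbb B$ to itself. Brouwer's theorem gives $y$ with $G(y)=x$. This proves the claim for $T=2Mt$, and hence for all large $T$. For $\lambda_1$, use $\lambda_1/(Mt)$ in the definition of $G$.

Finally, let $g$ be negatively curved, and let the $\gamma_b$ be distinct primitive unoriented $g$-geodesics. Choose smooth functions $f_b\ge0$, with $f_b$ positive somewhere on $\gamma_b$ and zero on the other curves. The metrics $\exp(2\sum s_bf_b)\,g$ are negatively curved for small $s$. By the first variation formula, their length vector has invertible diagonal derivative at $s=0$. By (C3), $(\ell_g(\gamma_b))_b$ is an interior point of $\mathcal K$. ∎

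**Proof of Theorem D.** (1) By Theorem A and (C4), each point of $\mathbb P\mathcal C_{\rm fill}$ is a $\bar d$-limit of classes $[\mu^1_{\rho_n}]$ with $\rho_n\in\mathrm{Hit}_n$. Completeness of $\bar d$ identifies the completion. Properness gives a finite $\varepsilon/2$-net in each bounded set, and hence the assertion about bounded sets.

For filling $\mu$ and $\nu$, put $\mu_s=(1-s)\mu+s\nu$ and $r_*=\sup_\gamma i(\nu,\gamma)/i(\mu,\gamma)$. If $s<s'$, then $(1-s'+s'r)/(1-s+sr)$ is increasing in $r$. Therefore
$$d(\mu_s,\mu_{s'})=\psi(s')-\psi(s),\qquad\psi(s)=\log\big(h(\mu_s)(1-s+sr_*)\big).$$
So $d$ is additive along the segment, which is thus a geodesic.

(2) Let $g'$ be a hyperbolic metric. Choose a smooth function $f\le1$ that equals 1 exactly on the geodesic $c$. For small $s>0$, the metric $g=e^{-2sf}g'$ is negatively curved. The curve $c$ is also a $g$-geodesic, since $df=0$ along it. For every closed $g$-geodesic $\gamma$,
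$$\frac{\ell_{g'}(\gamma)}{\ell_g(\gamma)}\le\frac1{\ell_g(\gamma)}\int_\gamma e^{sf}\,dl_g\le e^s,$$
with equality throughout for $\gamma=c$.

Suppose these ratios tend to $e^s$ along a sequence $\gamma_m$. Every limit of the normalized orbit measures is then a flow-invariant measure supported over $c$. Hence $[\gamma_m]\to[c]$. It follows that the supremum of the ratios over $[\gamma]\notin\mathcal N$ is strictly less than $e^s$.

By Theorem A, for all large $n$ we can approximate both $\ell_g$ and $\ell_{g'}$ uniformly, up to scale, by Hilbert lengths in $\mathrm{Hit}_n$. The strict inequality persists.

For the last assertion, take $c$ non-simple and $\mathcal N=\{[\mu]:i(\mu,\mu)>0\}$. This neighbourhood contains no simple curve. ∎

## References

[Ba] D. Baraglia, *Cyclic Higgs bundles and the affine Toda equations*, Geom. Dedicata 174 (2015).

[Bo] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).

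[BIPP] M. Burger, A. Iozzi, A. Parreau, M. B. Pozzetti, *Currents, systoles, and compactifications of character varieties*, Proc. Lond. Math. Soc. 123 (2021).

[CDPW] L. Carvajales, X. Dai, B. Pozzetti, A. Wienhard, *Thurston's asymmetric metrics for Anosov representations*, arXiv:2210.05292.

[CL] B. Collier, Q. Li, *Asymptotics of Higgs bundles in the Hitchin component*, Adv. Math. 307 (2017).

[CN] R. Casals, Y. J. Nho, *Spectral networks and Betti Lagrangians*, preprint (2025).

[GMN] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks*, Ann. Henri Poincaré 14 (2013).

[H] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).

[L1] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[L2] F. Labourie, *Cross ratios, surface groups, PSL(n,R) and diffeomorphisms of the circle*, Publ. Math. IHÉS 106 (2007); arXiv:math/0502441.

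[LW] F. Labourie, R. Wentworth, *Variations along the Fuchsian locus*, Ann. Sci. Éc. Norm. Supér. 51 (2018); arXiv:1506.01686.

[LTW] J. Loftin, A. Tamburelli, M. Wolf, *Limits of cubic differentials and buildings*, preprint (2022).

[MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).

[Mo] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).

[O] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

[PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).

[R] C. Reid, *Boundary currents of Hitchin components*, arXiv:2504.12294.

[Sa] J. Sapir, *An extension of the Thurston metric to projective filling currents*, arXiv:2210.08130.

[Ta] C. H. Taubes, *Self-dual Yang–Mills connections on non-self-dual 4-manifolds*, J. Differential Geom. 17 (1982).

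[T] W. Thurston, *Minimal stretch maps between hyperbolic surfaces*, preprint (1986).

[V] W. Veech, *Flat surfaces*, Amer. J. Math. 115 (1993).

[W] E. Witten, *Supersymmetry and Morse theory*, J. Differential Geom. 17 (1982).
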